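\documentclass{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,framed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\st}{start}
\DeclareMathOperator{\en}{end}

\title{\Large Deterministic Fully Dynamic $(1\pm\eps)$ Graph Sparsification\\ via Additive Error on Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
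\maketitle

\begin{abstract}
We consider the problem of maintaining a $(1\pm\eps)$ cut or spectral sparsifier of an $n$-vertex graph under edge insertions and deletions. Randomized algorithms solve it in polylogarithmic amortized update time, and a very recent one does so against an adaptive adversary. To our knowledge, no deterministic algorithm maintained such a sparsifier of nearly linear size in $o(n)$ time per update, even for cuts and with amortization. We show that randomness is not needed for subpolynomial update time. For every constant $\delta>0$, we give a deterministic algorithm that maintains a $(1\pm\eps)$-spectral sparsifier with $n\poly(\eps^{-1}\log n)$ edges in $O(n^\delta)$ worst-case update time, for polynomially bounded weights. For constant $\eps$, another choice of parameters gives $n^{1+o(1)}$ edges and $n^{o(1)}$ worst-case update time.

The main tool is a deterministic rule for repairing a sparse subgraph after deletions. The rule only guarantees an additive error, and expander decomposition turns that error into a multiplicative one.
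\end{abstract}

\section{Introduction}\label{sec:intro}

Sparsification lets an algorithm work on a graph with nearly linearly many edges in place of a dense input \cite{BK96,ST11}. When the input changes over time, the sparsifier has to change with it. If the updates come from a program that reads the sparsifier, they depend on the random choices that built it, and the usual sampling analysis fails. A deterministic algorithm has no such difficulty, since it is correct on every update sequence.

Let $G=(V,E,w)$ be an undirected graph with $n$ vertices and positive weights. Its Laplacian is given by $x^\top L_Gx=\sum_{uv\in E}w(uv)(x_u-x_v)^2$. A \emph{$(1\pm\eps)$-spectral sparsifier} of $G$ is a reweighted subgraph $H$ with
\[
(1-\eps)\,x^\top L_Gx\le x^\top L_Hx\le(1+\eps)\,x^\top L_Gx\qquad\text{for all }x\in\mathbb{R}^V.
\]
Taking $x\in\{0,1\}^V$ shows that $H$ preserves every cut. In the \emph{fully dynamic} problem, $G$ starts with no edges, each update inserts or deletes one edge, and a sparsifier is required after every update.

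Abraham, Durfee, Koutis, Krinninger and Peng \cite{ADK16} achieved polylogarithmic amortized update time when the updates are fixed in advance. Bernstein et al.\ \cite{BBP22} handled adaptive adversaries, with a polylogarithmic approximation factor in place of $1\pm\eps$. Meierhans, Probst Gutenberg and Saranurak \cite{MPS25} made that update time worst-case, and a very recent paper \cite{ASR26} achieves $1\pm\eps$ against an adaptive adversary in polylogarithmic amortized time. All of these algorithms are randomized. Pointing to the lack of fast deterministic static algorithms, Bernstein et al.\ saw ``little chance'' of maintaining sparsifiers deterministically. The deterministic baseline for error $1\pm\eps$ runs the algorithm of Batson, Spielman and Srivastava \cite{BSS12} inside the sparsification tree of Eppstein et al.\ \cite{EGIN97}, and takes superlinear time per update.

We give a deterministic algorithm whose size and update time are both optimal up to $n^{o(1)}$ factors.

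\begin{theorem}\label{thm:main}
Let $\eps\in(0,1)$, $W\ge1$, and let $h$ be an integer with $2\le h\le\log\log n$. There is a deterministic algorithm that maintains a $(1\pm\eps)$-spectral sparsifier $H$ of a fully dynamic $n$-vertex graph with weights in $[1,W]$, such that
\[
|E(H)|\le n\left(\frac{\log n}{\eps}\right)^{2^{O(h)}}\log(2W)
\]
and the worst-case update time is $n^{O(1/h)+o(1)}$.
\end{theorem}

After each update, the algorithm returns a pointer to a search tree that stores $H$. It can also list all changes to $H$ explicitly, in which case the same time bound holds in the amortized sense.

Suppose that $W\le\poly(n)$. A large constant $h$ gives $n\poly(\eps^{-1}\log n)$ edges and update time $O(n^\delta)$, for any fixed $\delta>0$. The choice $h=\lfloor\log\log\log n\rfloor$ gives $n^{1+o(1)}$ edges and update time $n^{o(1)}$ for all $\eps\ge2^{-\log^{0.99}n}$. Table~\ref{tab} compares these bounds with earlier ones. The randomized algorithms remain faster, and we do not obtain polylogarithmic update time.

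Section~\ref{sec:main} derives Theorem~\ref{thm:main} from a data structure with additive error. That structure is built in Section~\ref{sec:additive}, using an edge coloring computed in Section~\ref{sec:coloring}. Section~\ref{sec:apps} gives applications and Section~\ref{sec:conclusion} lists open questions.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{c|c|c|c|c}
\textbf{Reference}&\textbf{Type}&\textbf{Factor}&\textbf{Edges}&\textbf{Update time}\\\hline
\cite{ADK16}&Randomized, oblivious&$1\pm\eps$&$n\polylog n$&$\polylog n$, amortized\\
\cite{BBP22}&Randomized, adaptive&$\polylog n$&$n\polylog n$&$\polylog n$, amortized\\
\cite{MPS25}&Randomized, adaptive&$\polylog n$&$n\polylog n$&$\polylog n$, worst-case\\
\cite{ASR26}&Randomized, adaptive&$1\pm\eps$&$n\polylog n$&$\polylog n$, amortized\\
\cite{BSS12,EGIN97}&Deterministic&$1\pm\eps$&$O(n)$&$\poly(n)$, worst-case\\
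\textbf{Theorem~\ref{thm:main}}&Deterministic&$1\pm\eps$&$n\polylog n$&$O(n^\delta)$, worst-case\\
\textbf{Theorem~\ref{thm:main}}&Deterministic&$1\pm\eps$&$n^{1+o(1)}$&$n^{o(1)}$, worst-case
\end{tabular}
\caption{Fully dynamic spectral sparsifiers, for constants $\eps,\delta>0$ and polynomially bounded weights.}\label{tab}
\end{table}

\subsection{Related Work}
Chuzhoy et al.\ \cite{CGL20} compute expander decompositions deterministically in almost linear time, and derive static sparsifiers with approximation factor $n^{o(1)}$. Chuzhoy and Parter \cite{CP26} maintain spanners, which preserve distances, deterministically. Among randomized results, Goranci et al.\ \cite{GKP26} obtain $(1\pm\eps)$-sparsifiers under adaptive insertions, and Beimel et al.\ \cite{BKM22} use differential privacy to protect numerical estimates from an adaptive adversary. Sparsifiers with additive error were studied in the static setting by Bansal, Svensson and Trevisan \cite{BST19}.

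Our starting point is the work of Aamand et al.\ \cite{ACD25} on a different problem, the differentially private release of all cuts. Their error bound has since been improved \cite{FLP26,EKK26}. We borrow their way of using expanders, and privacy plays no role here.

\subsection{Technical Contribution}
We first describe two natural approaches and where they stop. In this overview, $\eps$ and $h$ are constants.

\paragraph{Approach 1: Recompute.} One can split the edges into groups, sparsify each group, and merge the results along a tree. An update then recomputes sparsifiers with $\Omega(n)$ edges. So even a linear-time static algorithm gives only linear update time.

\paragraph{Approach 2: Resample.} One can sample edges and, when deletions damage the sample at a vertex, draw a new sample there \cite{BBP22}. This repair is local. Its analysis, however, needs coins that the adversary has not yet seen.

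\paragraph{Our approach.} Aamand et al.\ \cite{ACD25} have a primitive that pays an additive error for each vertex of a cut. They run it inside expanders, where this error is a small fraction of the cut, and pass the remaining edges to an algorithm that benefits from their small number. We follow this plan with a deterministic dynamic primitive. Sparsifying expander by expander goes back to Spielman and Teng \cite{ST11}, and to \cite{BBP22} for dynamic graphs. Like Fan et al.\ \cite{FLP26}, we split vertices into ports of bounded degree and repeat the reduction on ever sparser graphs.

One round divides the number of edges by roughly a parameter $q$, and its output is the input of the next round. The values of $q$ multiply to about $n$ over all rounds. Hence a round must make far fewer than $q$ changes to its output per change to its input. Ours makes polylogarithmically many, however large $q$ is.

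\paragraph{Repair without coins.} We color the edges with $\Z_q$ so that each color class, scaled by $q$, approximates the adjacency matrix with accuracy far better than $1/q$. Each vertex $v$ holds a \emph{shift} $s(v)\in\Z_q$, and we keep an edge $uv$ if its color is $s(u)+s(v)$. The adjacency matrix is then well approximated for \emph{every} choice of shifts. A vertex that has lost many of its kept edges moves to its least damaged shift. This disturbs the degrees of its neighbors, and a vertex whose degree drifts too far has to keep all of its edges. That costs $q$ times as much as a move, but a maximal inequality shows that it happens $q$ times less often.

\paragraph{Finding the coloring.} A random coloring works. The trace estimate that proves this involves too many closed walks to derandomize quickly. We build a much smaller family of walks by repeatedly pairing walks with a common start, so that the ends of the new walks agree in one more hash value each time. After $h$ rounds no open walk is left. This bounds the spectral norm by a short explicit polynomial at each vertex, and the method of conditional expectations applies.

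\section{Preliminaries}\label{sec:prelim}

Graphs are simple and undirected, and they are unweighted unless stated otherwise. We identify an edge set $F$ with the graph it forms. If $F$ has maximum degree $k$, then $\|L_F\|\le2k$, where $\|\cdot\|$ is the spectral norm. Logarithms are base $2$. We work on a word RAM in which an operation on weights, including rounding to a power of a given base, has unit cost.

The integer $h$ is fixed as in Theorem~\ref{thm:main}, so $n\ge16$. Constants in $O(\cdot)$ are absolute, and $o(1)$ terms depend only on $n$. Throughout,
\[
\xi=2h+1,\qquad \beta=\frac{2^{-h}}{32h},\qquad \kappa=\frac4\beta=128h2^h .
\]

\begin{definition}[Expander]
For a graph $X$ and $S\subseteq V(X)$, let $\vol(S)=\sum_{v\in S}\deg_X(v)$. The graph $X$ is a \emph{$\phi$-expander} if, for every $S$, at least $\phi\min\{\vol(S),\vol(V(X)\setminus S)\}$ edges leave $S$.
\end{definition}

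\begin{theorem}[Cheeger's inequality, see \cite{Chu97}]\label{thm:cheeger}
If $X$ is a $\phi$-expander, then for every vector $x$ there is a number $\mu$ with $\sum_v\deg_X(v)(x_v-\mu)^2\le2\phi^{-2}\,x^\top L_Xx$.
\end{theorem}

\begin{theorem}[\cite{CGL20}]\label{thm:decomp}
Given a graph with $m$ edges and an integer $1\le r\le\log m$, a deterministic algorithm partitions the vertices so that every part induces a $(\log m)^{-O(r^2)}$-expander and at most $m/2$ edges join different parts. It runs in time $m^{1+O(1/r)+o(1)}(\log m)^{O(r^2)}$.
\end{theorem}

Apply this theorem with $r=h$, and repeat on the edges between parts. Once at most $n$ edges remain, let each of them be an expander by itself. This gives the following.

\begin{corollary}\label{cor:decomp}
There is $\phi=(\log n)^{-O(h^2)}\le1$ for which the following holds. The edges of an $n$-vertex graph with at most $M$ edges, where $M\ge n$, can be partitioned deterministically in time $Mn^{O(1/h)+o(1)}$ into $\phi$-expanders that have $O(n\log n)$ vertices in total.
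\end{corollary}

\begin{theorem}[Expander pruning \cite{SW19}]\label{thm:prune}
Let $X$ be a $\psi$-expander with $m$ edges, accessed through adjacency lists, and let $F$ be a set of $b\le\psi m/10$ of its edges. In time $O(b\psi^{-2}\log m)$, a deterministic algorithm finds $P\subseteq V(X)$ with $\vol(P)\le8b/\psi$ such that removing $F$ and $P$ from $X$ leaves a $(\psi/6)$-expander.
\end{theorem}

\paragraph{Dynamic Algorithm Tools.} It is enough to handle a few batches of updates.

\begin{definition}[Batch algorithm]
A \emph{batch} is a set of edge deletions followed by a set of edge insertions, and its size is their total number. A \emph{batch algorithm of cost $\tau$} starts on the empty graph and accepts up to $\xi$ batches, one after another. On each batch of size $b\ge1$ it spends time at most $\tau b$, updates its output, and reports the changes to the output.
\end{definition}

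\begin{lemma}\label{lem:batch}
A deterministic batch algorithm of cost $\tau\le\poly(n)$ yields a deterministic fully dynamic algorithm with worst-case update time $\tau n^{1/h}\polylog n$. After each update, it points to an output of the batch algorithm for the current graph. The changes between consecutive outputs can be listed within the same time bound, amortized.
\end{lemma}

Reductions of this kind are due to Nanongkai, Saranurak and Wulff-Nilsen \cite{NSW17} and to Jin and Sun \cite{JS21}. Appendix~\ref{app:batch} proves the version stated here.

\section{Deterministic Dynamic Sparsifier}\label{sec:main}

This section proves Theorem~\ref{thm:main} from the following result, whose proof is in Section~\ref{sec:additive}.

\begin{theorem}\label{thm:additive}
Let $0<\theta\le1/(2\xi)$, let $q\ge30\theta^{-1}\log n$ be a power of two, and suppose that $d=q^\kappa\le n^{1/h}$. Let $Y$ be a graph with $n'$ vertices and at most $M\le n^2$ edges. There is a deterministic algorithm that preprocesses $Y$ and then accepts up to $\xi-1$ batches of deletions. After the preprocessing and after each batch, it holds disjoint sets $H_1,H_q$ of edges of the current graph $Y$ such that
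\begin{equation}\label{eq:additive}
\left|x^\top(L_{H_1}+qL_{H_q}-L_Y)x\right|\le16\xi^2\theta\sum_v\deg_Y(v)\,x_v^2\qquad\text{for all }x.
\end{equation}
Moreover:
\begin{itemize}
\item The preprocessing takes time $(M+n')n^{O(1/h)}$ and gives $|H_1|+|H_q|=O(M/q+n'd)$.
\item A batch of size $b$ takes time $bn^{O(1/h)}$ and makes $O(b/\theta)$ changes to $H_1$ and $H_q$.
\end{itemize}
\end{theorem}

Let $\phi$ be as in Corollary~\ref{cor:decomp} and let $C$ be a sufficiently large absolute constant. Set
\[
\eps'=\frac{\eps}{8\log n},\qquad \phi'=\frac{\phi}{6^{\xi}},\qquad
\theta=\frac{\eps'\phi'^2}{32\xi^2},\qquad
\rho=\frac{C\xi\log n}{\theta\phi'},\qquad c=\frac1{2\kappa h}.
\]
Then $\rho=(\eps^{-1}\log n)^{O(h^2)}$.

One round of our algorithm has a density parameter $\Delta$ with $\rho^{h/c}\le\Delta\le n$. It handles graphs with at most $M=n\Delta$ edges. Let $q$ be the largest power of two not exceeding $\Delta^{2c}$, and let $d=q^\kappa$. Since $\Delta^c\ge\rho$,
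\begin{equation}\label{eq:params}
q\ge\tfrac12\rho\Delta^c\ge\rho
\qquad\text{and}\qquad
d\le\Delta^{1/h}\le n^{1/h}.
\end{equation}
So these parameters satisfy the hypotheses of Theorem~\ref{thm:additive}.

The round partitions the current edges into expanders, called \emph{pieces}, and a set $R$ of \emph{loose} edges. Let $Y$ be the vertex-disjoint union of the pieces, in which a vertex has one copy for each piece that contains it. Initially all these objects are empty.

\begin{framed}
\noindent\textbf{Algorithm 1: One round, processing a batch of size $b$.}
\begin{enumerate}
\item If $b\ge\theta\phi'M/q$, \emph{rebuild}. Apply the batch, compute new pieces by Corollary~\ref{cor:decomp}, set $R=\emptyset$, and preprocess $Y$ by Theorem~\ref{thm:additive}.
\item Otherwise, let $\psi=\phi/6^i$, where $i$ batches have been processed since the last rebuild (or since the start, if there was none).
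\begin{enumerate}
\item Remove the deleted loose edges from $R$, and add the inserted edges to $R$.
\item For each piece $X$ that contains $b_X>0$ deleted edges, compute $P$ by Theorem~\ref{thm:prune} if $b_X\le\psi|E(X)|/10$, and let $P=V(X)$ otherwise. Remove the deleted edges and $P$ from $X$. Add the undeleted edges that left $X$ to $R$.
\item Give all edges that left $Y$ to the algorithm of Theorem~\ref{thm:additive}, as one batch.
\end{enumerate}
\item Report the net changes to $G'=R\cup H_1$ and $G''=H_q$.
\end{enumerate}
\end{framed}

\begin{theorem}\label{thm:round}
Suppose that $G$ has at most $n\Delta$ edges after every batch. Then Algorithm 1 is a deterministic batch algorithm of cost $n^{O(1/h)+o(1)}$. After every batch, $G'$ and $G''$ are edge-disjoint subgraphs of $G$, each has at most $n\Delta^{1-c}$ edges, and
\[
(1-\eps')L_G\preceq L_{G'}+qL_{G''}\preceq(1+\eps')L_G.
\]
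A batch of size $b$ makes at most $\rho b$ changes to $G'$ and $G''$ together.
\end{theorem}

The next three subsections prove this theorem. A rebuild uses up a batch, so at most $\xi-1$ batches follow it, as Theorem~\ref{thm:additive} requires.

\subsection{Approximation Guarantee}
The sets $R,H_1,H_q$ are disjoint subsets of $E(G)$. By Theorem~\ref{thm:prune} and induction, every piece is a $(\phi/6^i)$-expander $i$ batches after a rebuild. In particular, it is always a $\phi'$-expander.

Fix $x\in\mathbb{R}^V$. For each piece $X$, let $\mu_X$ be the number given by Theorem~\ref{thm:cheeger}. Define a vector $\tilde x$ on $Y$ by giving the copy of $v$ in $X$ the value $x_v-\mu_X$. The difference across every edge of $Y$ is the same in $\tilde x$ as in $x$, and loose edges contribute no error. Applying \eqref{eq:additive} to $\tilde x$ gives
\begin{align*}
\left|x^\top(L_{G'}+qL_{G''}-L_G)x\right|
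&\le16\xi^2\theta\sum_X\sum_v\deg_X(v)(x_v-\mu_X)^2\\
&\le\frac{32\xi^2\theta}{\phi'^2}\sum_Xx^\top L_Xx\ \le\ \eps'\,x^\top L_Gx.
\end{align*}

\subsection{Size and Number of Changes}
At a rebuild, $Y$ has $n'=O(n\log n)$ vertices. By \eqref{eq:params}, $dq\log n\le dq^2\le d^2\le\Delta$, so $n'd=O(M/q)$. Hence the output has $O(M/q)$ edges right after a rebuild.

In Step 2, a piece $X$ loses $O(b_X/\phi')$ edges for either choice of $P$. Thus $R$ changes by $O(b/\phi')$ edges, and Theorem~\ref{thm:additive} receives a batch of size $O(b/\phi')$. The output therefore changes by $O(b/(\theta\phi'))$ edges. This is at most $\rho b$, and it is also $O(M/q)$ because $b<\theta\phi'M/q$.

It follows that the output always has $O(\xi M/q)$ edges. By \eqref{eq:params}, this is $O(\xi/\rho)\cdot n\Delta^{1-c}\le n\Delta^{1-c}$. A rebuild at worst replaces the whole output, which makes $O(\xi M/q)=O(\xi b/(\theta\phi'))\le\rho b$ changes.

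\subsection{Running Time}
By \eqref{eq:params}, $1/(\theta\phi')\le q\le n^{1/h}$. Step 2 therefore takes time $bn^{O(1/h)}$, by Theorems~\ref{thm:prune} and~\ref{thm:additive}. A rebuild takes time $(M+b)n^{O(1/h)+o(1)}$, and it happens only if $M\le bq/(\theta\phi')\le bq^2$. This proves Theorem~\ref{thm:round}.

\medskip
It remains to compose the rounds. Both outputs of a round are unweighted, so we pass them to separate copies of the next round.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $G$ be unweighted. Put $\Delta_j=n^{(1-c)^j}$, and let $k\ge0$ be the least index with $\Delta_k<\rho^{h/c}$. If $k\ge1$, then $\Delta_{k-1}\ge\rho^{h/c}$, and so
\[
\log n\ \ge\ e^{c(k-1)}\,\frac hc\,\log\rho .
\]
Since $e^{c(k-1)}\ge1+c(k-1)\ge ck$, we obtain
\begin{equation}\label{eq:depth}
\rho^k\le n^{1/h},\qquad k\le\log n,\qquad 2^k\le2(\log n)^{1/c}.
\end{equation}
These bounds also hold if $k=0$.

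Consider a complete binary tree of depth $k$ with $G$ at the root. A node of depth $j<k$ runs Algorithm 1 on its graph with $\Delta=\Delta_j$. Its children hold $G'$ and $G''$, and receive the reported changes as their batches. Nodes are allocated on first use, and empty batches are skipped. By induction, a node of depth $j$ holds at most $n\Delta_j$ edges and receives at most $\xi$ batches.

The root has multiplier $1$. The child holding $G'$ inherits its parent's multiplier, and the child holding $G''$ gets that multiplier times the parent's $q$. Let $H$ be the union of the graphs at the leaves, each weighted by its multiplier. The leaves are edge-disjoint, so $H$ is a reweighted subgraph of $G$. Theorem~\ref{thm:round} and \eqref{eq:depth} give
\[
(1-\eps/8)L_G\preceq(1-\eps')^kL_G\preceq L_H\preceq(1+\eps')^kL_G\preceq(1+\eps/4)L_G
\]
and
\[
|E(H)|\le2^kn\rho^{h/c}\le n(\eps^{-1}\log n)^{2^{O(h)}}.
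\]
A batch of size $b$ at the root causes batches of total size at most $\rho^jb\le n^{1/h}b$ at depth $j$. So the tree is a batch algorithm of cost $n^{O(1/h)+o(1)}$.

For a weighted graph, round every weight down to a power of $1+\eps/4$. This multiplies each value $x^\top L_Gx$ by a factor in $[1-\eps/4,1]$. Run one tree for each of the $O(\eps^{-1}\log(2W))$ rounded weights, and scale its output by that weight. The union of the outputs is a $(1\pm\eps)$-spectral sparsifier of the claimed size. Each inserted or deleted edge goes to a single tree, so the cost is unchanged. Lemma~\ref{lem:batch} completes the proof.
\end{proof}

\section{Deterministic Additive Sparsification}\label{sec:additive}

We now prove Theorem~\ref{thm:additive}. The preprocessing uses the following theorem, which is proved in Section~\ref{sec:coloring}. We write $\Pi_U$ for the projection onto the coordinates in $U$.

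\begin{theorem}\label{thm:coloring}
Let $Z$ be a graph with $N\ge2$ vertices, adjacency matrix $A$, and maximum degree at most $d$, where $d\ge2^{32h}\log^2N$ is an integer. Let $2\le q\le d$ be a power of two. In time $N^{1+O(1/h)}d^{O(1)}$, a deterministic algorithm computes a coloring $\chi:E(Z)\to\Z_q$ and a set $U$ containing all but at most $4h^2qd^{-\beta}N$ vertices, such that the adjacency matrix $A_i$ of each color $i$ satisfies
\[
\|\Pi_U(qA_i-A)\Pi_U\|\le5qd^{1-\beta}.
\]
\end{theorem}

\paragraph{Ports.} At each vertex of the initial graph $Y$, divide the incident edges into sets of exactly $d$ edges, called \emph{ports}, and a remainder of fewer than $d$ edges. There are $N\le2M/d\le n^2$ ports. An edge that lies in a port at both of its ends joins these two ports. This defines a graph $Z$ on the ports with maximum degree at most $d$. The graph $Z$ never changes, and deleted edges are only marked as deleted. If $N<2$, we keep all edges in $H_1$ and are done.

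We have $d=q^\kappa\ge2^{32h}\log^2N$, so Theorem~\ref{thm:coloring} applies to $Z$. Let $E_i=\Pi_U(qA_i-A)\Pi_U$. Since $d^\beta=q^4$ and $q\ge2h$,
\begin{equation}\label{eq:E}
N-|U|\le N/q\qquad\text{and}\qquad\|E_i\|\le5d/q^3\quad\text{for all }i\in\Z_q.
\end{equation}

\paragraph{Shifts.} At any time, some ports of $U$ are \emph{active}, and each active port $v$ has a shift $s(v)\in\Z_q$. An edge $uv$ of $Z$, deleted or not, is \emph{inner} if $u$ and $v$ are both active. It is \emph{selected} if it is inner and $\chi(uv)=s(u)+s(v)$. A \emph{ghost} is a selected edge that has been deleted. The output is
\[
H_q=\{\text{undeleted selected edges}\},\qquad
H_1=\{\text{undeleted edges of $Y$ that are not inner}\}.
\]
Let $z_j$ be the indicator vector of the active ports with shift $j$, and put
\begin{equation}\label{eq:y}
y_i=\sum_{j\in\Z_q}E_{i+j}z_j\qquad(i\in\Z_q).
\end{equation}
For an active port $v$, this says that
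\begin{equation}\label{eq:ymeaning}
y_i(v)=q\cdot|\{\text{inner edges }uv:\chi(uv)=s(u)+i\}|-|\{\text{inner edges at }v\}|.
\end{equation}
Thus $y_i(v)$ is the error that the degree of $v$ would have if its shift were $i$.

The algorithm works in stages $r=1,\dots,\xi$. Stage $1$ ends the preprocessing, and each later stage handles one batch. The thresholds grow with $r$, which lets us charge the work of a stage to its own batch.

\begin{framed}
\noindent\textbf{Algorithm 2: Stage $r$.}

\smallskip\noindent
If $r=1$, start with no active ports and activate the ports of $U$ one at a time, each with shift $0$. If $r>1$, mark the edges of the batch as deleted. Then, while some active port $v$ meets one of the conditions below, apply to $v$ the first rule whose condition it meets.
\begin{enumerate}
\item[(a)] If more than $r\theta d$ of the $d$ edges in $v$ have been deleted, deactivate $v$ permanently.
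\item[(b)] If $|y_i(v)|>r\theta d$ for some $i\in\Z_q$, deactivate $v$ permanently.
\item[(c)] If $v$ has more than $2r\xi\theta d/q$ ghosts, change $s(v)$ to a value that minimizes the number of ghosts at $v$.
\end{enumerate}
\end{framed}

A \emph{step} is one activation or one application of a rule. Fix a stage, and let $b$ be its number of deletions, so that $b=0$ in stage $1$. Let $S_0$ count its activations, and let $S_{\rm a},S_{\rm b},S_{\rm c}$ count its applications of the three rules.

\begin{lemma}\label{lem:ac}
$S_{\rm a}\le2b/(\theta d)$ and $S_{\rm c}\le2bq/(\theta d)$. In particular, the stage terminates.
\end{lemma}
\begin{proof}
Rules (a) and (c) do not apply in stage $1$, so let $r\ge2$. A port deactivated by rule (a) had at most $(r-1)\theta d$ deleted edges when the previous stage ended. It therefore lost more than $\theta d$ edges in this batch. Each edge lies in at most two ports, which gives the first bound.

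For the second bound, let $T=\xi\theta d/q$ and consider
\[
\Phi=\sum_v\max\bigl\{0,\ (\text{number of ghosts at }v)-2(r-1)T\bigr\}.
\]
This is $0$ before the batch and at most $2b$ once the deletions are marked. Deactivation creates no ghosts. Suppose that rule (c) is applied to $v$. Rule (a) does not apply to $v$, so $v$ has at most $\xi\theta d$ deleted inner edges. Each of them is selected for exactly one value of $s(v)$. Hence the new shift leaves at most $T$ ghosts at $v$. The term of $v$ in $\Phi$ falls from more than $2T$ to $0$, and the other terms rise by at most $T$ in total. So $S_{\rm c}\le2b/T\le2bq/(\theta d)$. Finally, rule (b) is applied at most once to each port.
\end{proof}

The next lemma bounds the number of ports whose degree drifts at \emph{some} time during the stage. Its proof is the dyadic argument behind the Rademacher--Menshov inequality.

\begin{lemma}\label{lem:b}
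$S_{\rm b}\le(S_0+S_{\rm a}+S_{\rm c})/q$.
\end{lemma}
\begin{proof}
Let $S=S_0+S_{\rm a}+S_{\rm b}+S_{\rm c}$, and assume that $S\ge1$. Since $q/\theta\le d$, Lemma~\ref{lem:ac} gives $S\le2N+2b\le4n^2$. Append idle steps until the number of steps is a power of two $2^\lambda<2S$. Then $\lambda+1\le\log(16n^2)\le3\log n$.

Let $y_i^t$ be the vector \eqref{eq:y} after $t$ steps. Marking deletions does not affect it. For an interval $I$ of steps, let $\delta_{i,I}$ be the net change of $y_i$ over $I$. Each step affects one port, so the net change of each $z_j$ over $I$ has entries in $\{0,\pm1\}$ and at most $|I|$ nonzero entries. By \eqref{eq:E},
\[
\|\delta_{i,I}\|\le q\cdot\frac{5d}{q^3}\sqrt{|I|}.
\]
Every initial segment of steps is a disjoint union of at most $\lambda+1$ dyadic intervals. The lengths of all dyadic intervals sum to $(\lambda+1)2^\lambda$. By the Cauchy--Schwarz inequality,
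\begin{align*}
\sum_{i\in\Z_q}\sum_v\max_t\bigl(y_i^t(v)-y_i^0(v)\bigr)^2
&\le(\lambda+1)\sum_{i\in\Z_q}\ \sum_{I\text{ dyadic}}\|\delta_{i,I}\|^2\\
&\le q(\lambda+1)^22^\lambda\,\frac{25d^2}{q^4}
\ \le\ \frac{450\,d^2S\log^2n}{q^3}.
\end{align*}

Suppose that rule (b) deactivates $v$. Then $|y_i^0(v)|\le(r-1)\theta d$ for all $i$. For $r=1$ this holds because $y_i^0=0$, and for $r>1$ because $v$ was active when the previous stage ended. Hence $v$ contributes more than $\theta^2d^2$ to the left-hand side. Since $q\ge30\theta^{-1}\log n$,
\[
S_{\rm b}\le\frac{450\,S\log^2n}{\theta^2q^3}\le\frac S{2q}.
\]
In particular $S\le2(S-S_{\rm b})$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:error}
Inequality \eqref{eq:additive} holds at the end of every stage.
\end{lemma}
\begin{proof}
Define $\hat x$ on the ports by giving each active port the value of $x$ at its vertex, and every other port the value $0$. Let $L_{\rm sel},L_{\rm in},L_{\rm gh},L_{\rm del}$ be the Laplacians in $Z$ of the selected edges, the inner edges, the ghosts, and the deleted inner edges. All these edges join active ports, so
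\[
x^\top(L_{H_1}+qL_{H_q}-L_Y)x=\hat x^\top\bigl((qL_{\rm sel}-L_{\rm in})-qL_{\rm gh}+L_{\rm del}\bigr)\hat x.
\]
Rules (a) and (c) apply to no port, so $\|L_{\rm del}\|\le2\xi\theta d$ and $\|qL_{\rm gh}\|\le4\xi^2\theta d$.

Let $\hat x^{(j)}$ be the restriction of $\hat x$ to the active ports with shift $j$. By \eqref{eq:ymeaning},
\[
\hat x^\top(qL_{\rm sel}-L_{\rm in})\hat x
=\sum_{v\text{ active}}y_{s(v)}(v)\,\hat x_v^2-\sum_{j,j'\in\Z_q}(\hat x^{(j)})^\top E_{j+j'}\,\hat x^{(j')}.
\]
Rule (b) applies to no port, so the first sum has absolute value at most $\xi\theta d\|\hat x\|^2$. By \eqref{eq:E}, the second has absolute value at most
\[
\frac{5d}{q^3}\Bigl(\sum_j\|\hat x^{(j)}\|\Bigr)^2\le\frac{5d}{q^2}\|\hat x\|^2\le\theta d\|\hat x\|^2.
\]
The total error is at most $8\xi^2\theta d\|\hat x\|^2$. Every active port still contains at least $d-\xi\theta d\ge d/2$ undeleted edges. Hence $d\|\hat x\|^2\le2\sum_v\deg_Y(v)x_v^2$, with degrees taken in the current graph.
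\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Lemma~\ref{lem:error} gives the approximation guarantee. For the other claims, we use a consequence of \eqref{eq:ymeaning}: an active port to which rule (b) does not apply has at most $2d/q$ selected edges, whatever its shift is.

After stage $1$, at most $2N/q$ ports are inactive, by \eqref{eq:E} and Lemma~\ref{lem:b}. So $|H_1|\le n'd+2Nd/q$ and $|H_q|\le2Nd/q$. Since $Nd\le2M$, the size bound follows.

In a later stage, each deletion makes at most one change to the output, each deactivation at most $2d$, and each application of rule (c) at most $4d/q$. By Lemmas~\ref{lem:ac} and~\ref{lem:b}, the number of changes is at most
\[
b+2d(S_{\rm a}+S_{\rm b})+\frac{4d}qS_{\rm c}=O(b/\theta).
\]

For every port we store its numbers of deleted edges and of ghosts, and the $q$ values $y_i(v)$. We also keep a queue of the ports that meet some condition. A deletion affects two ports, and a step affects one port and its at most $d$ neighbors. Each therefore takes time $d^{O(1)}=n^{O(1/h)}$. Stage $1$ has $O(N)$ steps and a later stage has $O(b)$. Adding the time for Theorem~\ref{thm:coloring} gives the claimed bounds.
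\end{proof}

\section{Deterministic Edge Coloring}\label{sec:coloring}

This section proves Theorem~\ref{thm:coloring}. For a signing $\sigma\in\{\pm1\}^{E(Z)}$, let $A_\sigma$ be the signed adjacency matrix. We construct short polynomials that certify that $A_\sigma$ is small on most vertices.

Bilu and Linial \cite{BL06} studied signings of small norm, and Chu et al.\ \cite{CGP18} used short cycles for sparsification. Our pairing of walks combines the elimination by blocks of Blum, Kalai and Wasserman \cite{BKW03} with a sparse substitute for squaring, in the spirit of Rozenman and Vadhan \cite{RV05}.

Let $K$ be the least prime with $K\ge\max\{2h,N^{1/h}\}$, so that $K\le4hN^{1/h}$. Let $\ell$ be the least positive even integer with $d^\ell\ge K^{16}$. Put
\[
\gamma=d^{-\ell/(16h)},\qquad g=\lceil1/\gamma\rceil,\qquad D_i=d^\ell g^i\quad(0\le i\le h).
\]
Since $d\ge2^{32h}\log^2N$, we have $\ell\le2+(\log K)/(2h)\le4\log N$. Together with $h\ge2$ and $K^{16}\le d^\ell\le K^{16}d^2$, this gives
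\begin{equation}\label{eq:static}
2^h\ell\le\sqrt d,\qquad 4^\ell\le\frac1\gamma,\qquad d^{-\ell/8}\le\frac{\gamma^2}K,\qquad gK\le D_0,\qquad D_h\le d^{2\ell}\le N^{O(1/h)}d^{O(1)}.
\end{equation}

\begin{lemma}\label{lem:certificate}
In time $N^{1+O(1/h)}d^{O(1)}$, one can deterministically list the monomials of multilinear polynomials $P_v(\sigma)$, one for each vertex $v$ of $Z$, with the following properties.
\begin{itemize}
\item $P_v(\sigma)\ge0$ for every signing $\sigma$.
\item For a uniformly random signing, $\sum_v\E[P_v(\sigma)]\le4h^2\gamma N$.
\item If $P_v(\sigma)\le\sqrt\gamma$ for all $v$ in a set $U$, then $\|\Pi_UA_\sigma\Pi_U\|\le5d^{1-\beta}$.
\end{itemize}
\end{lemma}

\begin{proof}
For a walk $\omega$, let $\odd(\omega)$ be the set of edges that it traverses an odd number of times, and let $\sigma^\omega=\prod_{e\in\odd(\omega)}\sigma_e$. The \emph{tail} of $\omega$ is the walk formed by its last $\ell$ steps. Assign to the vertices $v$ distinct polynomials $f_v$ of degree less than $h$ over $\F_K$. This is possible because $K^h\ge N$.

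We need one counting bound. Let $F$ be a set of at most $\sqrt d$ edges and let $0<k\le\ell$. The number of walks of length $\ell$, with arbitrary endpoints, that take at least $k$ steps in $F$ is at most
\begin{equation}\label{eq:count}
2^\ell\cdot2|F|^{\lceil k\rceil}d^{\ell-\lceil k\rceil}\ \le\ 4^\ell d^{\ell-k/2}\ \le\ \gamma^{-1}d^{-k/2}D_0.
\end{equation}
To see this, choose $\lceil k\rceil$ positions that lie in $F$, choose the edge and its direction at the first of them, and extend the walk both ways one step at a time.

\paragraph{The lists.} We construct lists of walks $\cW_0,\dots,\cW_h$, with repetitions allowed, and distinct points $\alpha_0,\dots,\alpha_{h-1}\in\F_K$. They satisfy three invariants.
\begin{enumerate}
\item[(I1)] Every $\omega\in\cW_i$ has length $2^i\ell$, and at least $(\frac12-\frac i{4h})\ell$ steps of its tail lie in $\odd(\omega)$.
\item[(I2)] Each walk of length $\ell$ is the tail of at most $g^i$ members of $\cW_i$. Hence at most $D_i$ members end at any vertex. Also, at most $D_i$ members start at any vertex.
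\item[(I3)] For $i\ge1$, the endpoints $u,v$ of each member of $\cW_i$ are distinct, and $f_u(\alpha_j)=f_v(\alpha_j)$ for all $j<i$.
\end{enumerate}
Distinct polynomials of degree less than $h$ cannot agree at $h$ points. So (I3) implies that $\cW_h$ is empty.

Let $\cW_0$ consist of all walks of length $\ell$ that satisfy (I1). If a walk has $k$ steps that reuse an earlier edge, it uses at least $\ell-2k$ edges exactly once. An omitted walk therefore has more than $\ell/4$ such steps, and each of them has at most $\ell\le\sqrt d$ choices. So at most $2^\ell d^{\ell-\ell/8}\le\gamma D_0$ omitted walks start at any vertex. The omitted walks are closed under reversal, so the same bound holds for those that end at any vertex.

\paragraph{Pairing the walks.} Suppose that $\cW_i$ is given and $i<h$. An ordered pair $(\omega,\omega')$ of different members with the same start is \emph{bad} in two cases:
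\begin{itemize}
\item \emph{Type 1:} their ends differ, and at least $\ell/(4h)$ steps of the tail of $\omega'$ lie in $\odd(\omega)$.
\item \emph{Type 2:} their ends coincide, and $\odd(\omega)=\odd(\omega')$.
\end{itemize}
Fix $\omega$ and let $F=\odd(\omega)$, so that $|F|\le2^h\ell\le\sqrt d$. By \eqref{eq:count} and (I2), at most $\gamma^{-1}d^{-\ell/(8h)}D_i=\gamma D_i$ pairs $(\omega,\omega')$ have type 1. In a pair of type 2, the tail of $\omega'$ takes at least $\ell/4$ steps in $F$, by (I1). So at most $\gamma^{-1}d^{-\ell/8}D_i\le\gamma D_i/K$ pairs $(\omega,\omega')$ have type 2.

A point $\alpha\in\F_K$ divides $\cW_i$ into \emph{classes} according to the value of $(\st(\omega),f_{\en(\omega)}(\alpha))$. At least $K/2$ points are still unused, and a pair of type 1 falls within one class for fewer than $h$ of them. Let $\alpha_i$ be an unused point that minimizes the number of bad pairs within classes. By averaging, this number is at most
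\[
ND_i\Bigl(\frac{2h}K\,\gamma D_i+\frac{\gamma D_i}K\Bigr)\le\frac{3h\gamma ND_i^2}K.
\]

Next we split each class into \emph{groups} of at most $g$ members. For a class with $m$ members, open $\lfloor m/g\rfloor+\lceil D_i/(gK)\rceil$ empty groups. Insert the members one at a time, each into a non-full group in which it creates the fewest bad pairs. At least $D_i/(gK)$ groups are non-full at all times. So at most a $gK/D_i$ fraction of the bad pairs between a member and the earlier members of its class end up within a group. Consequently,
\begin{equation}\label{eq:bad}
\text{at most $3h\gamma ND_{i+1}$ bad pairs lie within groups.}
\end{equation}
The walks with a given start occupy at most $D_i/g+K\lceil D_i/(gK)\rceil\le3D_i/g$ groups.

Now consider each ordered pair $(\omega,\omega')$ within a group that has different ends and is not bad. Add to $\cW_{i+1}$ the walk that follows $\omega$ backwards and then $\omega'$ forwards. Its sign is $\sigma^\omega\sigma^{\omega'}$, and its tail is the tail of $\omega'$.

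We check the invariants. The odd set of the new walk contains $\odd(\omega')\setminus\odd(\omega)$. As the pair is not of type 1, (I1) follows. Each member of $\cW_i$ is the first entry of at most $g$ pairs and the second entry of at most $g$ pairs, and the new walk starts at $\en(\omega)$. This gives (I2). The polynomials of the two ends agree at $\alpha_i$ by the definition of a class. At each earlier point, both agree with the polynomial of the common start. This gives (I3).

\paragraph{The polynomials.} For $i<h$, let $\Gamma$ range over the groups of $\cW_i$. Let $B_{i,v}$ be the number of type 1 pairs within these groups that have $v$ as one of their two ends. Define
\[
P_{i,v}(\sigma)=\frac1{D_{i+1}}\Biggl(\sum_\Gamma\Bigl(\sum_{\omega\in\Gamma:\ \en(\omega)=v}\sigma^\omega\Bigr)^2+\frac{B_{i,v}}2\Biggr),
\qquad P_v=\sum_{i=0}^{h-1}P_{i,v},
\]
and make them multilinear using $\sigma_e^2=1$. They are nonnegative on signings.

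For a uniform signing, $\E[\sigma^\omega\sigma^{\omega'}]$ is $1$ if $\odd(\omega)=\odd(\omega')$ and $0$ otherwise. Hence $D_{i+1}\sum_v\E[P_{i,v}]$ equals $|\cW_i|$ plus the number of bad pairs within groups. By (I2) and \eqref{eq:bad},
\[
\sum_v\E[P_{i,v}]\le N/g+3h\gamma N\le4h\gamma N.
\]
Summing over $i$ proves the second property.

\paragraph{The norm bound.} Let $\sigma$ and $U$ be as in the third property, and let $x$ be a unit vector supported on $U$. Put
\[
Q_i=\frac1{D_i}\Bigl|\sum_{\omega\in\cW_i}\sigma^\omega x_{\st(\omega)}x_{\en(\omega)}\Bigr|.
\]
Apply the Cauchy--Schwarz inequality twice, first over the starting vertices and then over the at most $3D_i/g$ groups at each of them:
\[
D_i^2Q_i^2\le\sum_u\Bigl(\sum_{\omega\in\cW_i:\ \st(\omega)=u}\sigma^\omega x_{\en(\omega)}\Bigr)^2
\le\frac{3D_i}g\sum_\Gamma\sum_{\omega,\omega'\in\Gamma}\sigma^\omega\sigma^{\omega'}x_{\en(\omega)}x_{\en(\omega')}.
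\]
In the last sum, the pairs that produced $\cW_{i+1}$ contribute at most $D_{i+1}Q_{i+1}$. A pair of type 1 with ends $u,v$ contributes at most $(x_u^2+x_v^2)/2$. All other pairs have equal ends. The last two kinds together contribute at most $D_{i+1}\sum_vx_v^2P_{i,v}(\sigma)\le D_{i+1}\sqrt\gamma$. Since $D_{i+1}=gD_i$, we get
\[
Q_i^2\le3\bigl(Q_{i+1}+\sqrt\gamma\bigr).
\]
Starting from $Q_h=0$, downward induction gives $Q_i\le4(\sqrt\gamma)^{2^{i-h}}$.

The walks omitted from $\cW_0$ contribute to $A_\sigma^\ell$ a matrix whose absolute row and column sums are at most $\gamma D_0$. Its norm is therefore at most $\gamma D_0$. Since $\ell$ is even, Jensen's inequality in an eigenbasis of $A_\sigma$ gives
\[
(x^\top A_\sigma x)^\ell\le x^\top A_\sigma^\ell x\le d^\ell(Q_0+\gamma)\le5d^\ell(\sqrt\gamma)^{2^{-h}}=5d^{(1-\beta)\ell}.
\]
Taking $\ell$-th roots proves the third property.

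\paragraph{Running time.} For each level and each starting vertex, we inspect at most $D_h^2$ pairs of walks of length at most $\sqrt d$, and we try at most $K$ points. Each pair yields at most one monomial. By \eqref{eq:static}, the total time is $N(D_hKd)^{O(1)}=N^{1+O(1/h)}d^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coloring}]
The statement does not use the addition in $\Z_q$, so we may label the colors by $\F_2^{\log q}$. For a coloring $\chi$ and a nonzero $a\in\F_2^{\log q}$, define the signing $\sigma(a)$ by $\sigma(a)_e=(-1)^{\langle a,\chi(e)\rangle}$. If $\chi$ is uniformly random, then so is each $\sigma(a)$. By Lemma~\ref{lem:certificate}, the quantity
\[
\Psi(\chi)=\sum_v\sum_{a\ne0}P_v(\sigma(a))
\]
has expectation at most $4h^2q\gamma N$.

Color the edges one at a time, always choosing a color that minimizes the conditional expectation of $\Psi$. A monomial has conditional expectation zero as long as one of its edges is uncolored. So only the monomials that contain the current edge need to be evaluated, for each $a$ and each candidate color. The total time is $d^{O(1)}$ times the number of monomials and edges. The resulting coloring has $\Psi(\chi)\le4h^2q\gamma N$.

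Let $U$ be the set of vertices $v$ with $\sum_{a\ne0}P_v(\sigma(a))\le\sqrt\gamma$. All terms are nonnegative, so $U$ misses at most $4h^2q\sqrt\gamma\,N\le4h^2qd^{-\beta}N$ vertices. Lemma~\ref{lem:certificate} gives $\|\Pi_UA_{\sigma(a)}\Pi_U\|\le5d^{1-\beta}$ for every $a\ne0$. The theorem follows from the identity
\[
qA_i-A=\sum_{a\ne0}(-1)^{\langle a,i\rangle}A_{\sigma(a)}.\qedhere
\]
\end{proof}

\section{Applications}\label{sec:apps}

A deterministic static algorithm can be run on $H$ whenever a query arrives. We give two examples in which an answer can have size $\Omega(n)$, so that query time $n^{1+o(1)}$ is almost optimal. In both, $\eps\in(0,1)$ is a constant, $W\le\poly(n)$, and we take $h=\lfloor\log\log\log n\rfloor$. The weights of $H$ lie in $[1,2nW]$, because $H$ approximates the weighted degrees of $G$.

\paragraph{Laplacian Systems.} Write $\|x\|_L=\sqrt{x^\top Lx}$, and let $L^+$ be the pseudoinverse of $L$. An \emph{$\eps$-solution} of $Lx=f$, for $f$ in the range of $L$, is a vector $x$ with $\|x-L^+f\|_L\le\eps\|L^+f\|_L$. For a graph with $m$ edges and polynomially bounded weights, one can be computed deterministically in time $m^{1+o(1)}$ \cite{CGL20}.

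\begin{corollary}
There is a deterministic fully dynamic algorithm with $n^{o(1)}$ worst-case update time that, given $f$ in the range of $L_G$, returns an $\eps$-solution of $L_Gx=f$ in time $n^{1+o(1)}$.
\end{corollary}
\begin{proof}
Maintain $H$ with accuracy $\eps_0=\eps/3$, and return an $\eps_0$-solution $x$ of $L_Hx=f$. The two Laplacians have the same kernel, and $(1+\eps_0)^{-1}L_G^+\preceq L_H^+\preceq(1-\eps_0)^{-1}L_G^+$. Hence each of $\|x-L_H^+f\|_{L_G}$ and $\|L_H^+f-L_G^+f\|_{L_G}$ is at most $\frac{\eps_0}{1-\eps_0}\|L_G^+f\|_{L_G}\le\frac\eps2\|L_G^+f\|_{L_G}$.
\end{proof}

\paragraph{Minimum $s$-$t$ Cuts.} For polynomially bounded integer capacities, a minimum $s$-$t$ cut can be found deterministically in time $m^{1+o(1)}$ \cite{BCK23}.

\begin{corollary}
There is a deterministic fully dynamic algorithm with $n^{o(1)}$ worst-case update time that, given $s$ and $t$, lists the two sides of a $(1+\eps)$-approximate minimum $s$-$t$ cut in time $n^{1+o(1)}$.
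\end{corollary}
\begin{proof}
Maintain $H$ with accuracy $\eps_0=\eps/10$. On a query, round its weights down to multiples of $\eps_0$ and compute a minimum $s$-$t$ cut. In $G$, this cut is optimal up to a factor $(1+\eps_0)/(1-\eps_0)^2\le1+\eps$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that $(1\pm\eps)$-spectral sparsifiers of almost linear size can be maintained deterministically in subpolynomial worst-case time. One accurate edge coloring replaces the fresh samples of a randomized algorithm, and expanders absorb the additive error of the repairs.

Several questions remain. The first is whether deterministic polylogarithmic update time is possible. With our method, this would require faster algorithms both for the expander decomposition and for the coloring. The second is whether the size can be reduced to $n\eps^{-2}\polylog n$, with an exponent that does not depend on the update time. The third is whether the number of changes to the sparsifier, which we bound only in the amortized sense, can be made $n^{o(1)}$ for every single update.

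\appendix
\section{Proof of Lemma~\ref{lem:batch}}\label{app:batch}

\begin{proof}
Store the memory of the batch algorithm in a balanced search tree that is made persistent by path copying \cite{DSST89}. This costs a factor $O(\log n)$ in time. In return, any earlier state can be resumed without being copied or destroyed.

Let $a=\lceil n^{1/h}\rceil$, and let $G_t$ be the graph after $t$ updates. For each level $0\le j\le2h$ and each multiple $t$ of $a^j$, we define a state $\mathcal{S}(j,t)$ whose graph is $G_t$. For $t=0$ it is the initial state. For $t>0$ it arises from a \emph{parent} state by one batch:
\begin{itemize}
\item If $j=2h$, the parent is the initial state. The batch inserts the at most $n^2\le a^{2h}$ edges of $G_t$.
\item If $j<2h$, the parent is $\mathcal{S}(j+1,t')$, where $t'=\max\{0,(\lfloor t/a^{j+1}\rfloor-1)a^{j+1}\}$. The batch is the net effect of updates $t'+1,\dots,t$, and its size is less than $2a^{j+1}$.
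\end{itemize}
Every state is reached from the initial state by at most $2h+1=\xi$ batches.

We assemble the batches from a log of the updates. At level $2h$ we also use the edge list of the previous state of that level. Computing $\mathcal{S}(j,t)$ from its parent then takes time $a^{j+1}\tau\polylog n$. Spread this work evenly over updates $t,\dots,t+a^j-1$. The parent is ready in time: it is either the initial state, or it is finished by update $t'+a^{j+1}-1<t$. One state per level is under construction at any moment, so each update takes time $a\tau\polylog n$. The state $\mathcal{S}(0,t)$ is completed during update $t$, and we return a pointer to its output. A state of level $2h$ and all its descendants are obsolete after $O(a^{2h})$ updates. Their memory can then be reused, so the space stays polynomial.

To list the changes, store with each state the changes that its batch made to the output. To pass from $\mathcal{S}(0,t-1)$ to $\mathcal{S}(0,t)$, undo these lists up to the lowest common ancestor and apply them on the way down. The map $t\mapsto t'$ is nondecreasing, so each state is an ancestor of $\mathcal{S}(0,t)$ for an interval of values of $t$. Each list is therefore applied at most once and undone at most once. Up to a logarithmic factor, this costs no more than producing the lists did.
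\end{proof}

\end{document}
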